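\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\rk{\operatorname{rk}}
\newcommand\vol{\operatorname{vol}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\M{\mathfrak{M}}
\def\Sing{\mathfrak{S}}
\numberwithin{equation}{section}

\begin{document}

\title{Linear equations in primes on varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a nonsingular integral form of degree $d\geq 2$ in $n$ variables, and let $\psi_1,\dots,\psi_t$ be affine-linear forms with pairwise non-proportional linear parts. We prove the Hardy--Littlewood asymptotic for the number of solutions of $F(x)=\lambda$ at which every $\psi_i(x)$ is prime, in two situations. First, $F$ may be arbitrary, or a system of forms, if the $\psi_i$ fall into not too many classes with large common kernels. This covers any $t\leq c_dn^{1+1/2d}$ forms, and any number of forms in at most $k$ variables each once $n\geq n_0(d,k)$. Second, no condition on the $\psi_i$ is needed if $F$ is a quadratic form of Witt index at least four. The second argument also proves the Bateman--Horn conjecture for any number of multilinear forms, with Birch's rank condition imposed only on pairs. All the results save an arbitrary power of the logarithm.
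\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Green and Tao developed their equidistribution theory for polynomial orbits on nilmanifolds \cite{GT12}, whose multiparameter form was corrected in \cite{Err}, with a view to counting primes. Together with the inverse theorem for the Gowers norms \cite{GTZ}, it shows \cite{GT10} that a system $\Psi=(\psi_1,\dots,\psi_t)$ of integral affine-linear forms takes prime values with the expected frequency as $x$ ranges over a box. The only hypothesis is that $\Psi$ has \emph{finite complexity}: the linear parts $\dot\psi_i$ are non-zero and pairwise non-proportional. In this paper $x$ will range instead over the integer points of a variety of the kind studied by Birch \cite{Birch}.

Let $F=(F_1,\dots,F_R)$ be integral forms of degree $d\geq 2$ in $n$ variables. Given a box $\B\subset[-1,1]^n$, a real number $N\geq 2$ and $\lambda\in\Z^R$, put
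\[ V:=\{x\in N\B\cap\Z^n : F(x)=\lambda\}.\]
Extend the von Mangoldt function $\Lambda$ to an even function with $\Lambda(0)=0$, and write $\Lambda_p(m):=\frac{p}{p-1}1_{p\nmid m}$. The expected asymptotic is
\begin{equation}\label{HL}
\sum_{x\in V}\prod_{i=1}^t\Lambda(\psi_i(x))=N^{n-Rd}\Big(\beta_\infty\prod_p\beta_p+O_A(\log^{-A}N)\Big),
\end{equation}
where
\begin{align*}
\beta_\infty&:=\int_{\R^R}\int_{\B}e\big(\gamma\cdot(F(y)-\lambda N^{-d})\big)\,dy\,d\gamma,\\
\beta_p&:=\lim_{j\to\infty}p^{Rj}\,\E_{x\in(\Z/p^j\Z)^n}1_{F(x)\equiv\lambda \ (p^j)}\prod_{i=1}^t\Lambda_p(\psi_i(x)).
\end{align*}
When we say that \eqref{HL} holds, we mean for every $A>0$, and uniformly in $N$, $\B$, $\lambda$ and the constant terms, subject to $|\psi_i(0)|\leq N$.

The earlier work closest to this problem is as follows.

\begin{itemize}
\item Magyar and Titichetrakun \cite{MT} studied the same pairs $(F,\Psi)$, and found many solutions at which the $\psi_i(x)$ are \emph{almost} prime.

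\item When the $\psi_i$ are the $n$ coordinates, the asymptotic is due to Cook and Magyar \cite{CM}. The number of variables has since been greatly reduced; see \cite{LZ,DY}, and \cite{Zhao,Green} for quadrics. Yamagishi \cite{Yam} allows linear equations alongside the nonlinear ones, but each must involve many variables in terms of the total number of equations. This excludes, for instance, asking that $x_1$, $x_2$ and $x_1+x_2+1$ all be prime.

\item Higher order Fourier analysis has handled linear forms together with certain nonlinear conditions. These include polynomial progressions \cite{TZ,MTW}, representations by binary quadratic forms in separate variables \cite{Bien}, and prime values of one binary quadratic form \cite{GS,AW}.
\end{itemize}

The circle method meets a basic obstacle here. If $F$ is quadratic and $\Psi$ contains all the forms $x_i$ and $x_i+x_j+1$, then $e(\alpha F(x))$ is itself a product of bounded functions of the $\psi_i(x)$. So no minor arc estimate can hold for general bounded weights. We reverse the usual order of the steps. We first apply the Cauchy--Schwarz inequality on the variety, and then apply the circle method to the variety of parallelepipeds that results. By then the surviving weights are constant along a large subspace.

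To state the results, define the \emph{rank} $\rk f$ of a form $f$ to be the codimension of the complex variety $\{\nabla f=0\}$. Put $\rk F:=\min_{0\neq c\in\Z^R}\rk(c\cdot F)$. A single nonsingular form has rank $n$.

\begin{theorem}\label{main}
Let $\Psi$ have finite complexity. Suppose that there are subspaces $W_1,\dots,W_s$ of $\Q^n$ with the following properties.
\begin{itemize}
\item[(i)] Each $\dot\psi_i$ vanishes on at least one of the $W_u$.
\item[(ii)] The restriction of $F$ to the intersection of any $d+1$ or fewer of the $W_u$ has rank at least $d2^dR^2s^{2d}$.
\end{itemize}
Then \eqref{HL} holds.
\end{theorem}

Neither $t$ nor the complexity of $\Psi$ appears in the hypotheses, and there is no assumption on the real points of the variety.

\begin{corollary}\label{cor1}
Let $F$ be a nonsingular form of degree $d\geq 2$, and let $\Psi$ have finite complexity. Then \eqref{HL} holds in each of the following cases.
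\begin{itemize}
\item[(a)] We have $t\leq c_dn^{1+1/2d}$, where $c_d>0$ depends only on $d$.
\item[(b)] Each $\psi_i$ involves at most $k$ variables, and $n\geq d2^{d+1}(8(d+1)k)^{2dk}$.
\end{itemize}
\end{corollary}

The case of the coordinate forms is the Cook--Magyar theorem for a nonsingular form, though with more variables than are now known to suffice. The next statement joins Hua's theorem on sums of squares of primes to a configuration like those of Balog \cite{Balog}. It cannot be reached by applying \cite{GT10} on a linear subvariety, since a sphere contains no line.

\begin{corollary}\label{cor2}
Let $n$ be sufficiently large. Then every sufficiently large $\lambda\equiv n\pmod{24}$ is of the form $p_1^2+\dots+p_n^2$, where all the $p_i$, and all the numbers $p_i+p_j+1$ with $i<j$, are prime.
\end{corollary}

We have not been able to remove the hypothesis on $\Psi$ in general, even for the sphere. We can remove it for sufficiently isotropic quadrics.

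\begin{theorem}\label{quadric}
Let $F$ be a nonsingular quadratic form which vanishes on a four-dimensional subspace of $\Q^n$. Then \eqref{HL} holds for every $\Psi$ of finite complexity.
\end{theorem}

This applies to split forms in eight variables. By Meyer's theorem it also applies to every nonsingular form with $n\geq 11$ that has at least four eigenvalues of each sign. The same proof gives a new case of the multivariate Bateman--Horn conjecture \cite[Appendix A]{DS}.

\begin{theorem}\label{bh}
Let $t,d\geq 2$, and let $P_1,\dots,P_t$ be integral forms in $x=(v,w)\in\Z^n$ which have degree $d-1$ in $v$ and are linear in $w$. Suppose that $\rk(P_i,P_j)>3(d-1)2^d$ whenever $i\neq j$. Then
\[ \sum_{x\in N\B\cap\Z^n}\prod_{i=1}^t\Lambda(P_i(x))=N^n\Big(\vol(\B)\prod_p\E_{x\in\F_p^n}\prod_{i=1}^t\Lambda_p(P_i(x))+O_A(\log^{-A}N)\Big).\]
\end{theorem}

Birch's method imposes a rank condition on the whole family, so that $n$ must grow with $t$. Here, as in \cite{GT10}, a condition on pairs is enough. For example one may take any number of forms $\operatorname{Tr}(\alpha_iv^{d-1}w)$ on a fixed number field of degree greater than $3(d-1)2^d$, the $\alpha_i$ being algebraic integers which are pairwise independent over $\Q$. In the last two theorems the content is the asymptotic: particular prime points can often be found by specialising to \cite{GT10}.

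Nilsequences enter only through Leng's bound \cite{Leng} for the Gowers norms of the primes. It rests on his efficient version of the multiparameter theorem of \cite{GT12,Err}, and on \cite{LSS}. As in \cite{Leng,MTW}, this bound is strong enough that no sieve majorant is needed. Parallelepipeds on varieties have been used over finite fields by Kazhdan and Ziegler \cite{KZ} and by Sun \cite{Sun}, and in geometric Ramsey theory by Lyall and Magyar \cite{LM}. For Gowers norm control of linear systems with large coefficients, which is the theme of \S\ref{sec5}, compare \cite{GrT}.

\textsc{Notation.} Constants may depend on $F$, the $\dot\psi_i$, the $W_u$ and the $P_i$. We write $Y\lesssim Z$ for $Y\ll(\log N)^{O(1)}Z$. The letters $c>0$ and $C$ denote constants which may change from line to line. Exponents, including those hidden in $\lesssim$, never depend on the parameters $A$ and $B$. Multiplicative constants may do so, and are ineffective. A box is a product of intervals, $|\cdot|$ is the supremum norm, and $\|\cdot\|$ is the distance to the nearest integer vector. The parameter $X$ always satisfies $N\leq X\ll N^{O(1)}$.

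Put $\Delta_hf(x):=f(x)\overline{f(x+h)}$. For finitely supported $f:\Z\to\C$ and $k\geq 2$, define the Gowers norm by
\[ \|f\|_{k,X}^{2^k}:=X^{-k-1}\sum_{m,h_1,\dots,h_k\in\Z}\Delta_{h_1}\cdots\Delta_{h_k}f(m).\]
If $f$ is supported on $[-CX,CX]$, H\"older's inequality gives $\|f\|_{k,X}^{2^k}\ll X^{-1}\sum_m|f(m)|^{2^k}$.

\section{Some results on forms and on the primes}

\begin{lemma}\label{rank}
Composing a form with a linear map cannot increase its rank. Restricting it to a subspace of codimension $r$ lowers its rank by at most $2r$.
\end{lemma}
\begin{proof}
The singular locus of $f\circ T$ contains the preimage of that of $f$, and the preimage of a cone has codimension at most that of the cone. For the second claim, $r$ further homogeneous equations cut the singular locus of the restriction down to a subset of $\{\nabla f=0\}$. Its dimension is therefore at most $n-\rk f+r$, inside a space of dimension $n-r$.
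\end{proof}

Call a system $\Phi$ of $\rho$ integral forms of degree $d$ in $m$ variables a \emph{Birch system} if
\[ \kappa:=\frac{\rk\Phi}{2^{d-1}(d-1)\rho}>\rho+1.\]
This holds whenever $\rk\Phi\geq d2^d\rho^2$. For $T\geq 1$, let $\M(T)$ be the set of $\alpha\in(\R/\Z)^\rho$ with $\|q\alpha\|\leq TN^{-d}$ for some $1\leq q\leq T$. Its measure is $O(T^{\rho+1}N^{-\rho d})$. Put
\[ S^*(\alpha):=\sup_{\D,g}\Big|\sum_{z\in\D\cap\Z^m}e(\alpha\cdot\Phi(z)+g(z))\Big|,\]
where $\D$ ranges over boxes in $[-CN,CN]^m$ and $g$ over real polynomials of degree less than $d$. The following is a version of Birch's estimates with only logarithmic losses. We prove it in Appendix \ref{app}.

\begin{proposition}\label{birch}
Let $\Phi$ be a Birch system.
\begin{itemize}
\item[(i)] For $T\geq 1$ we have $\int_{\alpha\notin\M(T)}S^*(\alpha)\,d\alpha\lesssim N^{m-\rho d}T^{-c}$.
\item[(ii)] Uniformly in $\rho$-tuples $g$ of integer polynomials of degree less than $d$, the system $\Phi(z)+g(z)=0$ has $\lesssim N^{m-\rho d}$ solutions with $|z|\leq CN$.
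\item[(iii)] Let $a\in(\Q/\Z)^\rho$ have order $q$, and let $\xi\in\Q^m$. Then the mean value of $e(a\cdot\Phi(z)+\xi\cdot z)$ on $\Z^m$ is $O(q^{-\rho-1-c})$. Also $\int_\B e(\gamma\cdot\Phi(y))\,dy\ll(1+|\gamma|)^{-\rho-1-c}$ for boxes $\B\subset[-1,1]^m$.
\end{itemize}
\end{proposition}

We will often \emph{remove cutoffs}, in the following sense. If $J$ is an arithmetic progression with $N^{O(1)}$ terms, then $1_J(m)=\int_0^1a(\theta)e(\theta m)\,d\theta$ with $\int_0^1|a|\lesssim 1$. So in a finite sum we may trade boundedly many conditions of the type ``an integral affine form lies in a progression'' for a linear phase, losing a factor $\lesssim 1$.

We turn to the primes. For squarefree $q$ put
\[ \nu_q(m):=\prod_{p\mid q}(\Lambda_p(m)-1),\qquad \Lambda_Q^\sharp:=\sum_{q\leq Q}\mu^2(q)\nu_q.\]
The function $\Lambda_Q^\sharp$ is Heath-Brown's approximant \cite{HB}. Since
\begin{equation}\label{ram}
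\Lambda_p(m)-1=-\E_{b\in\F_p^\times}e(bm/p),
\end{equation}
it is a combination of characters of period at most $Q$, with coefficients of total size at most $Q$.

\begin{lemma}\label{sum}
Suppose that $|a(q_1,\dots,q_t)|\ll\prod_{p\mid q_1\cdots q_t}Cp^{-1-c}$ for squarefree $q_i$. Then the sum of $|a|$ over squarefree tuples with $\max_i q_i>Q$ is $O(Q^{-c/2})$.
\end{lemma}
\begin{proof}
At most $2^{t\omega(r)}$ tuples have least common multiple $r$, and only $r>Q$ occur. The series $\sum_r(2^tC)^{\omega(r)}r^{-1-c/2}$ converges.
\end{proof}

Our one deep input comes from combining \cite[Theorem 6]{Leng}, \cite[Theorem 2.5]{TT} and Siegel's theorem. With $z:=\exp(\log^{1/10}X)$, it states that
\begin{equation}\label{leng}
\Big\|\Big(\Lambda-\prod_{p<z}\Lambda_p\Big)1_{[1,X]}\Big\|_{k,X}\ll_{k,A}\log^{-A}X
\end{equation}
for all $k\geq 2$ and $A>0$. We need the analogous statement for $\Lambda^\sharp_Q$. The corresponding comparison for polynomial phases is in \cite{KMTT}.

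\begin{proposition}\label{model}
Let $k\geq 2$ and $1\leq Q\leq\log^BN$, and put $f:=(\Lambda-\Lambda_Q^\sharp)1_{[-X,X]}$. Then $\|f\|_{k,X}\ll Q^{-c_k}$, where $c_k:=2^{-k-1}$. Moreover $X^{-1}\sum_m|f(m)|^r\lesssim 1$ for each fixed $r\geq 1$.
\end{proposition}
\begin{proof}
We have $|\Lambda_Q^\sharp(0)|\leq Q$, and for $m\neq 0$
\[ |\Lambda_Q^\sharp(m)|\leq\prod_{p\leq Q}(1+|\Lambda_p(m)-1|)\ll\tau(m)\log 2Q.\]
The moment bound follows. For the Gowers norm it suffices, as $f$ is even, to work on $[1,X]$. We may assume that $X$ is large. Put $Y:=X^{2^{-k-2}}$ and $\Pi:=\prod_{p<z}p$. Then
\[ \prod_{p<z}\Lambda_p-\Lambda_Q^\sharp=g_1+g_2,\qquad g_1:=\sum_{\substack{q\mid\Pi\\ Q<q\leq Y}}\nu_q,\quad g_2:=\sum_{\substack{q\mid\Pi\\ q>Y}}\nu_q.\]
Rankin's trick with exponent $1/\log z$ gives
\[ |g_2(m)|\leq Y^{-1/\log z}\prod_{p<z}(1+3|\Lambda_p(m)-1|)\lesssim\exp(-c\log^{9/10}X)\tau(m)^2,\]
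so $g_2$ is negligible.

Expand $\|g_11_{[1,X]}\|_{k,X}^{2^k}$ as a sum over at most $Y^{2^k}$ tuples $(q_\omega)_{\omega\in\{0,1\}^k}$. Each tuple contributes the sum of the $1$-bounded function $\prod_\omega\nu_{q_\omega}(m+\omega\cdot h)$ over a convex body. This function has period at most $Y^{2^k}$, so we may replace it by its mean, with total error $O(Y^{2^{k+1}}/X)=O(X^{-1/2})$. The mean factors over the primes dividing some $q_\omega$. The factor at $p$ vanishes if $p$ divides only one of them. Otherwise it has size at most $(\E_m|\Lambda_p(m)-1|)^2=4p^{-2}$, because any two of the forms $m+\omega\cdot h$ are independent modulo $p$. By Lemma \ref{sum} the total is $O(Q^{-1/2})$. Now apply \eqref{leng}.
\end{proof}

The function $f$ here is unbounded, which we deal with once and for all.

\begin{lemma}\label{trunc}
Let $G:\Z\to\C$ satisfy $|G|\lesssim 1$. Suppose that $|X^{-1}\sum_mg(m)G(m)|\lesssim\|g\|_{k,X}^{c}$ for all $1$-bounded $g$ supported on $[-X,X]$. Then, with $f$ as in Proposition \ref{model}, we have $|X^{-1}\sum_mf(m)G(m)|\lesssim Q^{-c'}$ for some $c'=c'(c,k)>0$.
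\end{lemma}
\begin{proof}
We may take $c\leq 1$. Put $K:=Q^{cc_k/2}$, $f_2:=f1_{|f|>K}$ and $f_1:=f-f_2$. A sufficiently high moment of $f$ shows that $X^{-1}\sum_m|f_2(m)|^{2^k}\lesssim Q^{-2^k}$. Hence $f_2$ contributes $\lesssim Q^{-1}$, and $\|f_1\|_{k,X}\lesssim Q^{-c_k}$. The hypothesis, applied to $f_1/K$, shows that $f_1$ contributes $\lesssim KQ^{-cc_k}=Q^{-cc_k/2}$.
\end{proof}

\section{A generalised von Neumann theorem on varieties}

We use the Cauchy--Schwarz inequality in a form that asks only for upper bounds on numbers of configurations.

\begin{lemma}\label{cs}
Let $g:\Z^n\to\C$ be supported on a finite set $D$. Let $H_1,\dots,H_s$ be subgroups of $\Z^n$, and let $b_u$ be a $1$-bounded $H_u$-invariant function for each $u$. For $0\leq u\leq s$ put
\[ \Sigma_u:=\sum_{x\in\Z^n}\ \sum_{h_1\in H_1,\dots,h_u\in H_u}\Delta_{h_1}\cdots\Delta_{h_u}(gb_{u+1}\cdots b_s)(x).\]
Let $Y_u$ be the number of tuples $(x+H_u,h_1,\dots,h_{u-1})$, with $h_j\in H_j$, for which $x$ can be chosen so that $x+\omega\cdot h\in D$ for all $\omega\in\{0,1\}^{u-1}$. Suppose that $E_0,\dots,E_s>0$ and $\Theta\geq 1$ satisfy $Y_u\leq\Theta E_{u-1}^2/E_u$ for $1\leq u\leq s$. Then
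\[ |\Sigma_0|/E_0\leq\Theta(|\Sigma_s|/E_s)^{1/2^s}.\]
\end{lemma}
\begin{proof}
In $\Sigma_{u-1}$, sum first over $x$ in a coset of $H_u$. The factor coming from $b_u$ is constant on the coset, and at most $Y_u$ of these inner sums are non-zero. Cauchy--Schwarz gives $|\Sigma_{u-1}|^2\leq Y_u\Sigma_u$. Now iterate.
\end{proof}

The next lemma is the usual generalised von Neumann theorem, with a polynomial twist.

\begin{lemma}\label{gvn}
Let $\phi_0,\dots,\phi_l$ be integral affine forms on $\Z^m$ with fixed linear parts. Suppose that $\dot\phi_0$ is non-zero and is not a multiple of any other $\dot\phi_j$. Put $k:=\max(l,d+1)$. Let $\D\subset[-CX,CX]^m$ be a box, let $P$ be a real polynomial of degree at most $d$, and let the $f_j$ be $1$-bounded, with $f_0$ finitely supported. Then
\[ \Big|\sum_{z\in\D\cap\Z^m}e(P(z))\prod_{j=0}^lf_j(\phi_j(z))\Big|\lesssim X^m\|f_0\|_{k,X}.\]
\end{lemma}
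\begin{proof}
Choose $v_1,\dots,v_k\in\Z^m$ with $c_j:=\dot\phi_0(v_j)\neq 0$, and with $\dot\phi_j(v_j)=0$ for $j\leq l$. Apply Lemma \ref{cs} with $H_j=\Z v_j$, $g=1_\D\, e(P)\,f_0\circ\phi_0$ and $E_u=X^{m+u}$, noting that $Y_u\ll X^{m+u-2}$. It remains to show that $|\Sigma_k|\lesssim X^{m+k}\|f_0\|_{k,X}^{2^k}$.

The phase $e(P)$ disappears from $\Sigma_k$, since $k>d$. Write $h_j=y_jv_j$ and $z=z'+y_0v_1$, where $z'$ runs over $O(X^{m-1})$ coset representatives and $|y_j|\ll X$. Remove the cutoffs to $\D$. For fixed $z'$, the integers $a:=\phi_0(z')+c_1y_0$ and $a_j:=c_jy_j$ range over progressions, and we remove these cutoffs too. We are left with sums of the form
\[ \sum_{a,a_1,\dots,a_k\in\Z}e\Big(\theta_0a+\sum_j\theta_ja_j\Big)\Delta_{a_1}\cdots\Delta_{a_k}f_0(a).\]
The phase is a product of linear phases in $a$ and in the $a+a_j$. The Gowers norm is unchanged by such phases, so the Gowers--Cauchy--Schwarz inequality bounds the sum by $X^{k+1}\|f_0\|_{k,X}^{2^k}$.
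\end{proof}

We come to the main estimate of the paper.

\begin{proposition}\label{key}
Let $s\geq 0$, and let $W_0,\dots,W_s$ be subspaces of $\Q^n$. Suppose that $F$ has rank at least $d2^dR^2(s+1)^{2d}$ on the intersection of any $d+1$ or fewer of them. Let $\psi_0,\dots,\psi_t$ have finite complexity. Suppose that each $\dot\psi_i$ vanishes on some $W_u$, and that $\dot\psi_0$ vanishes on $W_0$ but on no other $W_u$. Then there is $k$ such that
\[ \Big|\sum_{x\in V}e(\theta\cdot x)\prod_{i=0}^tf_i(\psi_i(x))\Big|\lesssim N^{n-Rd}\|f_0\|_{k,N}^c\]
for all $\theta\in\R^n$ and all $1$-bounded $f_i$ with $f_0$ supported on $[-CN,CN]$.
\end{proposition}
\begin{proof}
\emph{The variety of parallelepipeds.} Write $\partial_hF(x):=F(x+h)-F(x)$, and $\partial_U:=\prod_{u\in U}\partial_{h_u}$ for $U\subset\{1,\dots,s\}$. Then $\partial_UF$ is a system of forms of degree $d$ in $(x,h_1,\dots,h_s)$. It vanishes if $|U|>d$, and it does not involve $x$ if $|U|=d$. By Newton's formula, $F$ equals $\lambda$ at every vertex $x+\omega\cdot h$ if and only if $F(x)=\lambda$ and $\partial_UF=0$ for $1\leq|U|\leq d$. The system $\Phi:=(\partial_UF)_{|U|\leq d}$ consists of $\rho_s$ forms, where
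\[ \rho_u:=R\sum_{j\leq d}\binom uj\leq R(u+1)^d.\]
We make two claims.
\begin{itemize}
\item[(a)] $\Phi$ is a Birch system on the space $Z'$ of tuples with $x\in W_0$ and $h_u\in W_0\cap W_u$ for all $u$.
\item[(b)] If $d<u\leq s$, the $\partial_UF$ with $U\subset\{1,\dots,u-1\}$ and $|U|=d$ form a Birch system on $W_1\times\dots\times W_{u-1}$.
\end{itemize}
To see (a), take a non-trivial integer combination $\sum_Uc_U\cdot\partial_UF$, and let $U$ be minimal with $c_U\neq 0$. For $y\in W_0\cap\bigcap_{u\in U}W_u$, substitute $x=y$, $h_u=y$ for $u\in U$, and $h_u=0$ otherwise. Only the term $U$ survives. It becomes $c_U\cdot F(y)$ multiplied by the $|U|$th forward difference of $j\mapsto j^d$ at $j=1$, which is positive. By Lemma \ref{rank} the combination has rank at least $d2^dR^2(s+1)^{2d}\geq d2^d\rho_s^2$. The same substitution proves (b).

\emph{Cauchy--Schwarz.} Let $H_u:=W_u\cap\Z^n$ and $w_u:=\dim W_u$. Let $I$ be the set of $i$ for which $\dot\psi_i$ vanishes on $W_0$. Group the factors $f_i\circ\psi_i$ with $i\notin I$ into $H_u$-invariant functions $b_u$, $1\leq u\leq s$. We apply Lemma \ref{cs} with $D=V$ and
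\[ g(x)=1_V(x)e(\theta\cdot x)\prod_{i\in I}f_i(\psi_i(x)),\qquad E_u=N^{n+w_1+\dots+w_u-d\rho_u}.\]
Only $O(N^{n-w_u})$ cosets of $H_u$ meet $N\B$. In a tuple counted by $Y_u$, the vectors $h_1,\dots,h_{u-1}$ have size at most $2N$ and satisfy the equations in (b), if there are any. Proposition \ref{birch}(ii) gives
\[ Y_u\lesssim N^{n-w_u+w_1+\dots+w_{u-1}-dR\binom{u-1}{d}}=E_{u-1}^2/E_u,\]
since $2\rho_{u-1}-\rho_u=R\binom{u-1}{d}$. It therefore suffices to prove that $|\Sigma_s|\lesssim E_s\|f_0\|_{k,N}^c$.

\emph{The circle method.} The sum $\Sigma_s$ runs over $z=(x,h_1,\dots,h_s)$ in the lattice $\Z^n\times H_1\times\dots\times H_s$. Identify this lattice with $\Z^m$ by extending a basis of its intersection with $Z'$. Thus $E_s=N^{m-d\rho_s}$, and $z$ is confined to a box $\D\subset[-CN,CN]^m$. Remove the cutoffs $x+\omega\cdot h\in N\B$, and detect the equations by orthogonality. For some $\theta'\in\R^m$ we obtain
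\[ |\Sigma_s|\lesssim\int|S(\alpha)|\,d\alpha,\qquad S(\alpha):=\sum_{z\in\D\cap\Z^m}G(z)e(\alpha\cdot\Phi(z)+\theta'\cdot z).\]
Here $G(z)$ is the product, over $i\in I$ and $\omega\in\{0,1\}^s$, of the numbers $f_i(\psi_i(x+\omega\cdot h))$, conjugated when $\omega$ has odd weight.

We estimate $S$ in two ways. The function $G$ is constant on each coset of $Z'$. On such a coset $\Phi$ agrees with $\Phi|_{Z'}$ up to terms of lower degree. Summing over the cosets, (a) and Proposition \ref{birch}(i) give
\[ \int_{\alpha\notin\M(T)}|S(\alpha)|\,d\alpha\lesssim E_sT^{-c}.\]
On the other hand, the linear part of $\psi_0(x)$ is not a multiple of that of any other form $\psi_i(x+\omega\cdot h)$. For $i\neq 0$ this is clear from the coefficients of $x$. For $i=0$ and $\omega\neq 0$ it holds because $\dot\psi_0$ does not vanish on any of $W_1,\dots,W_s$. So Lemma \ref{gvn} gives $|S(\alpha)|\lesssim N^m\|f_0\|_{k,N}$ for every $\alpha$. Using this on $\M(T)$, we find that
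\[ |\Sigma_s|\lesssim E_s\big(T^{\rho_s+1}\|f_0\|_{k,N}+T^{-c}\big).\]
Choosing $T\geq 1$ comparable to a small negative power of $\|f_0\|_{k,N}$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec4}

We first count with the approximants in place of $\Lambda$.

\begin{proposition}\label{mainterm}
Let $F$ be a Birch system, and let $\Psi$ have finite complexity. Then $\beta_\infty\ll 1$ and $\beta_p=1+O(p^{-1-c})$. If $1\leq Q\leq Q_1,\dots,Q_t\leq\log^BN$, then
\[ \sum_{x\in V}\prod_{i=1}^t\Lambda^\sharp_{Q_i}(\psi_i(x))=N^{n-Rd}\Big(\beta_\infty\prod_p\beta_p+O(Q^{-c})\Big).\]
\end{proposition}
\begin{proof}
For a periodic function $G$ on $\Z^n$, let $\Sing[G]$ be the sum over $a\in(\Q/\Z)^R$ of the mean value of $e(a\cdot(F(x)-\lambda))G(x)$. This sum and the outer integral in $\beta_\infty$ converge absolutely, by Proposition \ref{birch}(iii). We claim that if $G$ is a character whose period is at most a fixed power of $\log N$, then
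\begin{equation}\label{chars}
\sum_{x\in V}G(x)=N^{n-Rd}\big(\beta_\infty\Sing[G]+O_A(\log^{-A}N)\big).
\end{equation}
To see this, apply the circle method with $T$ a large power of $\log N$. Take as major arcs the points $a+\gamma N^{-d}$, with $a$ of order at most $T$ and $|\gamma|\leq T$. For large $N$ these arcs are disjoint. They cover $\M(T)$, so their complement is acceptable by Proposition \ref{birch}(i). On a major arc, split $x$ into residue classes and compare with an integral. This shows that $N^{-n}\sum_{x\in N\B}e((a+\gamma N^{-d})\cdot F(x))G(x)$ equals the mean value of $e(a\cdot F)G$ times $\int_\B e(\gamma\cdot F)$, with error $O(N^{-1/2})$. By Proposition \ref{birch}(iii), completing the sum over $a$ and the integral over $\gamma$ costs $O(T^{-c})$. This proves \eqref{chars}.

By \eqref{ram} and \eqref{chars}, it remains to sum $\Sing[\prod_i\nu_{q_i}\circ\psi_i]$ over squarefree $q_i\leq Q_i$. Let $\Sing_p$ be the part of $\Sing$ in which $a$ has $p$-power order. By the Chinese remainder theorem,
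\[ \Sing\Big[\prod_i\nu_{q_i}\circ\psi_i\Big]=\prod_pa_p(\{i:p\mid q_i\}),\qquad a_p(I):=\Sing_p\Big[\prod_{i\in I}(\Lambda_p\circ\psi_i-1)\Big].\]
Orthogonality gives $\sum_Ia_p(I)=\Sing_p[\prod_i\Lambda_p\circ\psi_i]=\beta_p$.

For $\xi\in\F_p^n$, Proposition \ref{birch}(iii) gives $\Sing_p[e(\xi\cdot x/p)]=1_{\xi=0}+O(p^{-1-c})$. In particular $a_p(\emptyset)=1+O(p^{-1-c})$. For non-empty $I$, expand $a_p(I)$ by \eqref{ram} as an average over $b\in(\F_p^\times)^I$. When $p$ is large the $\dot\psi_i$ are non-zero and pairwise independent modulo $p$. So the proportion of $b$ with $\sum_ib_i\dot\psi_i\equiv 0$ is zero if $|I|=1$, and at most $(p-1)^{-2}$ otherwise. Hence $a_p(I)\ll p^{-1-c}$. By Lemma \ref{sum} we may drop the conditions $q_i\leq Q_i$ at a cost of $O(Q^{-c})$. The completed sum is $\prod_p\beta_p$.
\end{proof}

Proposition \ref{key} does not control every form in $\Psi$ at once. We therefore replace the $\Lambda(\psi_i(x))$ one at a time, using approximants of rapidly increasing level.

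\begin{proposition}\label{crit}
Let $\Psi$ have finite complexity. Suppose that $F$, and its restriction to each $\ker\dot\psi_i$, are Birch systems. Suppose that for each $i$ there is $k$ such that
\begin{equation}\label{control}
\Big|\sum_{x\in V}e(\theta\cdot x)\prod_{j\geq i}f_j(\psi_j(x))\Big|\lesssim N^{n-Rd}\|f_i\|_{k,N}^c
\end{equation}
for all $\theta$ and all $1$-bounded $f_j$ supported on $[-CN,CN]$. Then \eqref{HL} holds.
\end{proposition}
\begin{proof}
Choose $X=CN$ so that $|\psi_i|\leq X$ on $[-N,N]^n$ for all $i$. Let $Q_i:=\log^{B_i}N$. Then $\prod_i\Lambda(\psi_i)-\prod_i\Lambda^\sharp_{Q_i}(\psi_i)$ is the sum over $i$ of
\begin{equation}\label{tele}
\prod_{j<i}\Lambda^\sharp_{Q_j}(\psi_j)\cdot(\Lambda-\Lambda^\sharp_{Q_i})(\psi_i)\cdot\prod_{j>i}\Lambda(\psi_j).
\end{equation}
Expand the first product into characters $e(\theta\cdot x)$, at a cost of $Q_1\cdots Q_{i-1}$. For each such character put
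\[ G(m):=N^{1+Rd-n}\sum_{x\in V:\ \psi_i(x)=m}e(\theta\cdot x)\prod_{j>i}\Lambda(\psi_j(x)).\]
Proposition \ref{birch}(ii), applied on a coset of $\ker\dot\psi_i$, shows that
\begin{equation}\label{hyp}
\#\{x\in V:\psi_i(x)=m\}\lesssim N^{n-1-Rd}.
\end{equation}
Thus $|G|\lesssim 1$, and \eqref{control} supplies the other hypothesis of Lemma \ref{trunc}. The sum of \eqref{tele} over $V$ is therefore
\[ \ll N^{n-Rd}(\log N)^CQ_1\cdots Q_{i-1}Q_i^{-c},\]
with $c$ and $C$ independent of the $B_j$. Choose $B_1\leq\dots\leq B_t$ in turn so that $cB_i\geq A+C+B_1+\dots+B_{i-1}$, and apply Proposition \ref{mainterm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u(i)$ be the largest $u$ for which $\dot\psi_i$ vanishes on $W_u$, and order the forms so that $u(i)$ is non-decreasing. Since $W_{u(i)}\subset\ker\dot\psi_i$, Lemma \ref{rank} shows that $F$ and its restriction to $\ker\dot\psi_i$ are Birch systems. Apply Proposition \ref{key} to the forms $\psi_i,\dots,\psi_t$ and the spaces $W_{u(i)},\dots,W_s$, the first of each playing the role of $\psi_0$ and $W_0$. This gives \eqref{control}, and Proposition \ref{crit} applies.
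\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Suppose that each $W_u$ has codimension at most $n/(4d+4)$. By Lemma \ref{rank}, $F$ has rank at least $n/2$ on the intersection of any $d+1$ of them. So Theorem \ref{main} applies when $n\geq d2^{d+1}s^{2d}$.

For (a), divide the forms into classes of size at most $n/(4d+4)$, and let the $W_u$ be the common kernels of the classes. For (b), divide the variables into $M:=8(d+1)k$ blocks of size at most $2n/M$. For each choice of $k$ blocks, take the space of vectors vanishing on them. This gives $s\leq M^k$ spaces with the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Apply Corollary \ref{cor1}(b) with $F=\sum_i x_i^2$, $k=2$, $N=\sqrt\lambda$ and $\B=[0,1]^n$. Then $\beta_\infty$ is a positive constant. For $p=2$, take all the $x_i$ odd and use $\lambda\equiv n\pmod 8$. For odd $p$, take $x_i\in\{-1,\dots,-(p-1)/2\}$ modulo $p$. Then no $x_i$ or $x_i+x_j+1$ is divisible by $p$, and each $x_i^2$ can be any non-zero square. We can therefore arrange that $F(x)\equiv\lambda\pmod p$: by hypothesis if $p=3$, and by the Cauchy--Davenport theorem if $p\geq 5$. Hensel's lemma now bounds each $\beta_p$ below independently of $\lambda$, and so $\prod_p\beta_p\gg 1$. By \eqref{hyp}, proper prime powers contribute $\lesssim N^{n-5/2}$ to \eqref{HL}.
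\end{proof}

\section{Removing the restriction on the linear forms}\label{sec5}

In Theorems \ref{quadric} and \ref{bh} the range of summation splits into pieces of affine lattices, on which all the functions concerned are linear. Either the lattices or the forms have coefficients as large as a power of $N$. The next lemma shows that this does no harm if every \emph{pair} of forms is well distributed. For a subgroup $H\leq\Z^n$, write $M(H):=\#\{h\in H:|h|\leq 4N\}$.

\begin{lemma}\label{fibre}
Let $K\leq\Z^n$, and let $D$ be the intersection of a coset of $K$ with a box in $[-N,N]^n$. Let $s\geq 1$, let $\phi_0,\dots,\phi_s$ be integral affine forms bounded by $X$ on $[-N,N]^n$, and put $K_j:=K\cap\ker\dot\phi_j$. Suppose that $Z>0$ and $\Theta\geq 1$ satisfy
\begin{equation}\label{pair}
M(K_j)\leq\Theta Z/X\quad(0\leq j\leq s),\qquad M(K_0\cap K_j)\leq\Theta Z/X^2\quad(1\leq j\leq s).
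\end{equation}
Then, for all $\theta$ and all $1$-bounded $f_j$ with $f_0$ supported on $[-CX,CX]$,
\[ \Big|\sum_{x\in D}e(\theta\cdot x)\prod_{j=0}^sf_j(\phi_j(x))\Big|\lesssim\Theta^CZ\|f_0\|_{k,X}^c.\]
Neither $k$ nor the constants depend on $K$ or the $\phi_j$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{cs} with $H_j=K_j$, $g=1_D\,e(\theta\cdot x)\,f_0\circ\phi_0$ and $E_u=Z(Z/X)^u$. For $x\in D$ the coset $x+K_u$ is determined by $\phi_u(x)$. Hence
\[ Y_u\ll X(\Theta Z/X)^{u-1}\leq\Theta^sE_{u-1}^2/E_u.\]
In $\Sigma_s$ the point $x$ lies in the given coset with $|x|\leq N$, and $h_j\in K_j$ with $|h_j|\leq 2N$. Remove the cutoffs to the box, and collect terms according to $m=\phi_0(x)$ and $m_j=\dot\phi_0(h_j)$. This leaves sums of the form
\[ \sum_{|m|,|m_1|,\dots,|m_s|\leq 2X}a_0(m)a_1(m_1)\cdots a_s(m_s)\,\Delta_{m_1}\cdots\Delta_{m_s}f_0(m).\]
Two points $x$ with the same value of $m$ differ by an element of $K_0$, so $|a_0|\leq M(K_0)$. Similarly $|a_j|\leq M(K_0\cap K_j)$. Apply Lemma \ref{gvn}, with $m+m_1+\dots+m_s$ as the distinguished form. The sum is
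\[ \lesssim(\Theta Z/X)(\Theta Z/X^2)^sX^{s+1}\|f_0\|_{k,X}=\Theta^{s+1}E_s\|f_0\|_{k,X},\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quadric}]
We have $n\geq 8$, so $F$ has rank at least $6$ on every hyperplane. Thus $F$ and these restrictions are Birch systems. By Proposition \ref{crit} it suffices to show, for each $i$, that
\begin{equation}\label{goal}
\Big|\sum_{x\in V}e(\theta\cdot x)\prod_{j=1}^tf_j(\psi_j(x))\Big|\lesssim N^{n-2}\|f_i\|_{k,N}^c
\end{equation}
whenever the $f_j$ are $1$-bounded and $f_i$ is supported on $[-CN,CN]$. By adding a form with $f_j=1$, we may assume that $t\geq 2$.

Let $L$ be a four-dimensional rational subspace on which $F$ vanishes. We first arrange that the $\dot\psi_j$ are pairwise independent on $L$. The representation of $\operatorname{SO}(F)(\C)$ on $\bigwedge^2\C^n$ is irreducible, so the translates of $\bigwedge^2L$ span it. Hence, for each pair of forms, independence on $gL$ is a non-empty Zariski open condition on $g$. The group is connected, and its rational points are Zariski dense by the Cayley parametrisation. So some rational $g$ works for all pairs, and we replace $L$ by $gL$.

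Identify $H:=L\cap\Z^n$ with $\Z^4$. For $h\in H$ we have
\[ F(x+h)=F(x)+v(x)\cdot h,\]
where $v:\Z^n\to\Z^4$ is linear, vanishes on $H$, and has rank $4$. There are $O(N^{n-4})$ cosets of $H$ meeting $N\B$. On them $|v|\ll N$, and each value of $v$ occurs for $O(N^{n-8})$ of them. On such a coset, $V$ is either empty or the intersection of $N\B$ with a coset of $K(v):=\{h\in H:v\cdot h=0\}$.

We now count. If $0\neq a\in\Z^4$ and $|a|\ll N$, then the lattice orthogonal to $a$ has determinant $\asymp|a|/\gcd(a)$, and it contains three independent vectors of size $O(N)$. It therefore has $O(N^3\gcd(a)/|a|)$ points of size $O(N)$. Applying this with $a=h$, we find that a fixed primitive sublattice $\Gamma\leq H$ of rank $r\in\{2,3\}$ satisfies
\[ \sum_{|v|\ll N}M(K(v)\cap\Gamma)\ll N^4+N^3\sum_{\substack{0\neq h\in\Gamma\\ |h|\ll N}}\frac{\gcd(h)}{|h|}\lesssim N^{r+2}.\]
Applying it with $a=v$ gives
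\[ \sum_{|v|\ll N}M(K(v))^2\ll N^8+N^6\sum_{0<|v|\ll N}\frac{\gcd(v)^2}{|v|^2}\ll N^8.\]

Take $\Gamma$ to be the kernel in $H$ of one or two of the $\dot\psi_j$. By Markov's inequality, \eqref{pair} holds for $K=K(v)$, $\phi_0=\psi_i$, $Z=N^2$ and $X=CN$, apart from $\lesssim N^4/\Theta$ exceptional values of $v$. By Cauchy--Schwarz, the cosets with exceptional $v$ contain
\[ \lesssim N^{n-8}(N^4/\Theta)^{1/2}(N^8)^{1/2}=N^{n-2}\Theta^{-1/2}\]
points of $V$. By Lemma \ref{fibre}, the other cosets contribute $\lesssim N^{n-2}\Theta^C\|f_i\|_{k,N}^c$ to \eqref{goal}. Optimising $\Theta$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bh}]
Each $P_i$, and each pair $(P_i,P_j)$, is a Birch system. Suppose that $w$ has $n'$ coordinates. For fixed $v$ we apply Lemma \ref{fibre} to the linear forms $P_j(v,\cdot)$, with $K=\Z^{n'}$, $Z=N^{n'}$ and $X=CN^d$. By Proposition \ref{birch}(ii), the means of $M(K_j)$ and $M(K_i\cap K_j)$ over $|v|\leq N$ are $\lesssim Z/X$ and $\lesssim Z/X^2$ respectively. So \eqref{pair} fails for a proportion $\lesssim 1/\Theta$ of the $v$. Treating these trivially and optimising $\Theta$, we obtain
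\[ \Big|\sum_{x\in N\B\cap\Z^n}\prod_{j=1}^tf_j(P_j(x))\Big|\lesssim N^n\|f_i\|_{k,X}^c\]
for each $i$, whenever the $f_j$ are $1$-bounded and $f_i$ is supported on $[-X,X]$.

Each value of $P_i$ is taken $\lesssim N^{n-d}$ times, again by Proposition \ref{birch}(ii). We may therefore replace each $\Lambda(P_i)$ by $\Lambda^\sharp_{Q_i}(P_i)$ as in the proof of Proposition \ref{crit}. This time we simply bound $|\Lambda^\sharp_{Q_j}|$ by $Q_j$ in the first product of \eqref{tele}.

Splitting into residue classes shows that the resulting sum is
\[ N^n\vol(\B)\sum_{q_i\leq Q_i}\prod_pa_p(\{i:p\mid q_i\})+O(N^{n-1/2}),\]
where the $q_i$ are squarefree and $a_p(I):=\E_{x\in\F_p^n}\prod_{i\in I}(\Lambda_p(P_i(x))-1)$. If $|I|=1$, then $a_p(I)\ll p^{-2}$ by \eqref{ram} and Proposition \ref{birch}(iii). The same proposition shows that one form vanishes modulo $p$ with probability $O(p^{-1})$, and two with probability $O(p^{-2})$. Since $|\Lambda_p(m)-1|\leq\min(1,1_{p\mid m}+2/p)$, we also have $a_p(I)\ll p^{-2}$ when $|I|\geq 2$. Lemma \ref{sum} completes the sum to the stated product.
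\end{proof}

\appendix

\section{A lemma about exponential sums}\label{app}

Here we prove Proposition \ref{birch}. The argument is Birch's \cite{Birch}, with the use of the rational pencil introduced by Dietmann \cite{Diet} and Schindler \cite{Sch}. The main point is that
\begin{equation}\label{weyl}
S^*(\alpha)\lesssim N^mT^{-\kappa}\qquad\text{for }\alpha\notin\M(T).
\end{equation}

Let $\Gamma_{r,j}(\mathbf z)$ be the coefficient of $z_j$ in $\partial_{z^{(1)}}\cdots\partial_{z^{(d-1)}}\Phi_r(z)$. This is an integral multilinear form in $\mathbf z=(z^{(1)},\dots,z^{(d-1)})$. For $1\leq H\leq N$, let $\mathcal N(H)$ be the set of integral $\mathbf z$ with $|\mathbf z|\leq H$ and
\[ \Big\|\sum_r\alpha_r\Gamma_{r,j}(\mathbf z)\Big\|\leq H^{d-1}N^{-d}\qquad(1\leq j\leq m).\]
Weyl differencing, which removes the terms of lower degree, and Davenport's shrinking lemma give
\begin{equation}\label{shrink}
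(N^{-m}S^*(\alpha))^{2^{d-1}}\ll(\log N)^mH^{-m(d-1)}|\mathcal N(H)|;
\end{equation}
see \cite[Lemmas 2.1--2.4]{Birch}.

Consider the matrix with $\rho$ rows whose columns are the vectors $(\Gamma_{r,j}(\mathbf z))_r$, for $1\leq j\leq m$ and $\mathbf z\in\mathcal N(H)$. Its entries are $O(H^{d-1})$. If it has a non-zero $\rho\times\rho$ minor, Cramer's rule shows that $\alpha\in\M(C_0H^{\rho(d-1)})$ for a constant $C_0\geq 1$. If not, there is a non-zero $c\in\Z^\rho$ such that $\mathcal N(H)$ lies in the cone defined by $\sum_rc_r\Gamma_{r,j}=0$, $1\leq j\leq m$. This cone meets the diagonal in the singular locus of $c\cdot\Phi$, so its dimension is at most $m(d-1)-\rk\Phi$. Its degree is bounded, and hence $|\mathcal N(H)|\ll H^{m(d-1)-\rk\Phi}$ uniformly in $c$.

Now define $H$ by $C_0H^{\rho(d-1)}=T$. If $1\leq H\leq N$, then \eqref{weyl} follows from \eqref{shrink}. If $H<1$ it is trivial. If $H>N$ it is vacuous, because $T\geq N^{\rho d/(\rho+1)}$ and so $\M(T)$ is the whole torus by Dirichlet's theorem.

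Part (i) follows by summing \eqref{weyl} over the sets $\M(2^{j+1}T)\setminus\M(2^jT)$, since $\kappa>\rho+1$. Part (ii) follows from (i) with $T=1$, orthogonality, and the trivial bound on $\M(1)$.

In (iii), the mean value vanishes unless $q\xi\in\Z^m$. In that case apply \eqref{weyl} with $N=q$ and $T=q/2$, as we may when $q\geq 2$ because $a\notin\M(q/2)$. For the integral, suppose that $|\gamma|\geq 2$, and take $N=|\gamma|^{\kappa+2}$ and $T=|\gamma|/2$. Then $\alpha:=\gamma N^{-d}$ lies outside $\M(T)$. The integral differs from $N^{-m}\sum_{z\in N\B}e(\alpha\cdot\Phi(z))$ by $O(|\gamma|/N)$, so \eqref{weyl} applies again. In both cases the logarithms are absorbed because $\kappa>\rho+1$.

\begin{thebibliography}{99}

\bibitem{AW} N.~Achenjang and K.~Woo, \emph{Prime values of linear forms and a quadratic form: one proof and two arithmetic applications,} arXiv:2611.16062.

\bibitem{Balog} A.~Balog, \emph{Linear equations in primes,} Mathematika \textbf{39} (1992), 367--378.

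\bibitem{Bien} P.-Y.~Bienvenu, \emph{Asymptotics for some polynomial patterns in the primes,} arXiv:1511.07317.

\bibitem{Birch} B.~J.~Birch, \emph{Forms in many variables,} Proc. Roy. Soc. Ser. A \textbf{265} (1962), 245--263.

\bibitem{CM} B.~Cook and \'A.~Magyar, \emph{Diophantine equations in the primes,} Invent. Math. \textbf{198} (2014), 701--737.

\bibitem{DS} K.~Destagnol and E.~Sofos, \emph{Rational points and prime values of polynomials in moderately many variables,} arXiv:1801.03082.

\bibitem{DY} Y.~Diao and S.~Yamagishi, \emph{Prime points on smooth hypersurfaces,} arXiv:2610.09735.

\bibitem{Diet} R.~Dietmann, \emph{Weyl's inequality and systems of forms,} Q. J. Math. \textbf{66} (2015), 97--110.

\bibitem{Green} B.~J.~Green, \emph{Quadratic forms in 8 prime variables,} preprint (2021).

\bibitem{GS} B.~J.~Green and M.~Sawhney, \emph{Primes of the form $p^2+nq^2$,} arXiv:2410.04189.

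\bibitem{GT10} B.~J.~Green and T.~C.~Tao, \emph{Linear equations in primes,} Ann. of Math. (2) \textbf{171} (2010), 1753--1850.

\bibitem{GT12} B.~J.~Green and T.~C.~Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds,} Ann. of Math. (2) \textbf{175} (2012), 465--540.

\bibitem{Err} B.~J.~Green and T.~C.~Tao, \emph{On the quantitative distribution of polynomial nilsequences -- erratum,} arXiv preprint (2013).

\bibitem{GTZ} B.~J.~Green, T.~C.~Tao and T.~Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm,} Ann. of Math. (2) \textbf{176} (2012), 1231--1372.

\bibitem{GrT} L.~Grimmelt and J.~Ter\"av\"ainen, \emph{Random linear configurations in dense sets and primes,} arXiv:2607.28091.

\bibitem{HB} D.~R.~Heath-Brown, \emph{The ternary Goldbach problem,} Rev. Mat. Iberoamericana \textbf{1} (1985), 45--59.

\bibitem{KZ} D.~Kazhdan and T.~Ziegler, \emph{Properties of high rank subvarieties of affine spaces,} Geom. Funct. Anal. \textbf{30} (2020), 1063--1096.

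\bibitem{KMTT} B.~Krause, H.~Mousavi, T.~C.~Tao and J.~Ter\"av\"ainen, \emph{Pointwise convergence of bilinear polynomial averages over the primes,} arXiv:2409.10510.

\bibitem{Leng} J.~Leng, \emph{Efficient equidistribution of nilsequences,} arXiv:2312.10772.

\bibitem{LSS} J.~Leng, A.~Sah and M.~Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm,} arXiv:2402.17994.

\bibitem{LZ} J.~Liu and L.~Zhao, \emph{On forms in prime variables,} arXiv:2105.12956.

\bibitem{LM} N.~Lyall and \'A.~Magyar, \emph{Weak hypergraph regularity and applications to geometric Ramsey theory,} Trans. Amer. Math. Soc. Ser. B \textbf{9} (2022), 160--207.

\bibitem{MT} \'A.~Magyar and T.~Titichetrakun, \emph{Almost prime solutions to diophantine systems of high rank,} arXiv:1607.05773.

\bibitem{MTW} L.~Matthiesen, J.~Ter\"av\"ainen and M.~Wang, \emph{Quantitative asymptotics for polynomial patterns in the primes,} arXiv:2405.12190.

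\bibitem{Sch} D.~Schindler, \emph{A variant of Weyl's inequality for systems of forms and applications,} arXiv:1403.7156.

\bibitem{Sun} W.~Sun, \emph{Spherical higher order Fourier analysis over finite fields I--IV,} preprints (2023).

\bibitem{TT} T.~C.~Tao and J.~Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions,} arXiv:2107.02158.

\bibitem{TZ} T.~C.~Tao and T.~Ziegler, \emph{Polynomial patterns in the primes,} arXiv:1603.07817.

\bibitem{Yam} S.~Yamagishi, \emph{Prime solutions to polynomial equations in many variables and differing degrees,} arXiv:1703.03332.

\bibitem{Zhao} L.~Zhao, \emph{The quadratic form in nine prime variables,} Nagoya Math. J. \textbf{223} (2016), 21--65.

\end{thebibliography}
\end{document}
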